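\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\db}{\overline\partial}

\begin{document}

\noindent{\LARGE Uniqueness of balanced metrics on the unit disc\\[4pt] and on the complex plane}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent\textbf{Abstract}\quad
A K\"ahler metric is balanced, in the sense of Donaldson, if its Rawnsley $\varepsilon$-function is constant. On a compact polarized manifold such a metric is unique up to automorphisms. In the noncompact case uniqueness has been an open problem even for the unit disc. We solve this problem for all simply connected Riemann surfaces. Every balanced metric on the disc is a multiple of the hyperbolic metric. Every balanced metric on the plane is Euclidean or is a restricted Fubini--Study metric. We make no assumption of symmetry, completeness, growth or boundary regularity.

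\smallskip\noindent
\textbf{Keywords}\quad Balanced metrics \textperiodcentered\ Weighted Bergman kernels \textperiodcentered\ Berezin transform

\section{Introduction}

Balanced metrics are the quantized counterparts of K\"ahler metrics of constant scalar curvature. On a compact polarized manifold with discrete automorphism group, Donaldson \cite{Do} obtained a metric of constant scalar curvature, when one exists, as a limit of balanced metrics. On any compact polarized manifold, two balanced metrics for the same polarization differ by an automorphism, see \cite{Do} and Arezzo--Loi \cite{AL}. These results rest on finite dimensional moment map arguments, which are not available on a noncompact manifold.

Let $\varphi$ be a smooth strictly plurisubharmonic function on a domain $\Omega\subset\C^n$, let $\omega=\frac{\sqrt{-1}}{2\pi}\partial\db\varphi$, and let $K_\varphi$ be the reproducing kernel of
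$$\HH_\varphi=\Big\{F\in\mathrm{Hol}(\Omega):\int_\Omega|F|^2e^{-\varphi}\frac{\omega^n}{n!}<\infty\Big\}.$$
The $\varepsilon$-function of Rawnsley \cite{Ra} is $\varepsilon(z)=e^{-\varphi(z)}K_\varphi(z,z)$. If $\Omega$ is simply connected, it depends only on $\omega$.

\begin{Definition}
The metric $\omega$ is balanced if $\varepsilon$ is a positive constant.
\end{Definition}

Engli\v s \cite{En} raised the problems of existence and uniqueness of balanced metrics on domains. The basic examples are homogeneous, see Loi--Mossa \cite{LM}. For symmetric domains the range of parameters is known exactly.

\begin{Theorem}\label{LZ}\textup{(Loi--Zedda \cite{LZ})}
Let $\omega_B$ be the Bergman metric of an irreducible bounded symmetric domain of genus $p$. Then $\beta\omega_B$ is balanced exactly when $\beta>(p-1)/p$.
\end{Theorem}

Feng--Tu \cite{FT} found balanced metrics on certain nonhomogeneous Hartogs domains over products of symmetric domains. Hence the balanced condition does not force homogeneity in general.

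Much less is known about uniqueness. Bommier-Hato, Engli\v s and Youssfi \cite[Section 5]{BEY} record it as open even for the unit disc $\D$; see also \cite{BEY2}. Engli\v s \cite{En} constructed a family of metrics on $\D$ which are balanced up to an error smooth on $\overline\D$, so the singularity of the kernel at the boundary cannot decide the question. For $\C^n$, Greco--Loi \cite{GL} ask whether there is a complete balanced metric other than the Euclidean one.

The closest uniqueness theorems assume rotational symmetry. They concern a simpler equation, in which the unknown volume form $\omega^n/n!$ is replaced by Lebesgue measure $dm$.

\begin{Theorem}\textup{(Cuccu--Loi \cite{CL}, Greco--Loi \cite{GL})}
Let $\varphi$ be radial, and let $\widetilde K$ be the Bergman kernel of the measure $e^{-\varphi}dm$.

$(i)$ If $\Omega=\C^n$ and $e^{-\varphi(z)}\widetilde K(z,z)$ is a positive constant, then $\omega$ is Euclidean.

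$(ii)$ If $\Omega=\D$, $e^{-3\varphi(z)}\widetilde K(z,z)$ is a positive constant, and $e^{-\varphi}$ is an entire function of $|z|^2$, then $\omega$ is the hyperbolic metric.
\end{Theorem}

Part $(i)$ relies on a theorem of Miles--Williamson \cite{MW}. A version on $\C$ with a marked point, again with a fixed volume form, is treated by Sun--Sun \cite{SS} and Sun \cite{Su}.

In this paper we determine all solutions of Donaldson's original equation on $\D$ and on $\C$. Write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\db$.

\begin{Theorem}\label{disc}
A K\"ahler metric $\omega$ on $\D$ is balanced if and only if
$$\omega=-\alpha\,dd^c\log(1-|z|^2)\quad\text{for some }\alpha>1.$$
In this case $\varepsilon=1-1/\alpha$.
\end{Theorem}

\begin{Theorem}\label{plane}
A K\"ahler metric $\omega$ on $\C$ is balanced if and only if, after an affine change of the variable, one of the following holds.

$(i)$ $\omega=dd^c|z|^2$, and $\varepsilon=1$.

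$(ii)$ $\omega=m\,dd^c\log(1+|z|^2)$ for a positive integer $m$, and $\varepsilon=1+1/m$.

\noindent In particular, every complete balanced metric on $\C$ is Euclidean.
\end{Theorem}

The uniformization theorem and uniqueness on the sphere now give the following result.

\begin{Corollary}
A balanced metric on a simply connected Riemann surface has constant curvature, of the same sign as $\varepsilon-1$. Two balanced metrics on the same simply connected surface with the same value of $\varepsilon$ differ by an automorphism.
\end{Corollary}

\begin{Remark}
The last statement fails on the bidisc. The products of two metrics from Theorem \ref{disc} with a fixed value of $(1-1/\alpha_1)(1-1/\alpha_2)$ form a one-parameter family. We do not treat higher dimensions or multiply connected surfaces.
\end{Remark}

Uniqueness of the complete hyperbolic metric follows from the Ahlfors--Schwarz lemma. The balanced equation is nonlocal and has no evident maximum principle. We replace the maximum principle by exact relations which hold for every weight. The first is a quantized Liouville equation (Theorem \ref{theta}). It is an integrated form of the Ward identity of random matrix theory \cite{AHM,AKM}. The others compare a weight $\nu$ with $(1-|z|^2)\nu$ and with $(1+|z|^2)\nu$ (Lemmas \ref{sharp} and \ref{sphere}).

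Section 2 treats arbitrary weights. Section 3 treats bounded perturbations of the standard weights on $\D$. Theorem \ref{disc} is proved in Section 4. Theorem \ref{plane} is proved in Section 5, which uses only Section 2.

\section{The reproducing kernel of an arbitrary weight in one variable}

Let $dA=\pi^{-1}dx\,dy$ and $\partial=\partial/\partial z$. Then $dd^cF=\partial\db F\,dA$, and $dd^c\log|z|^2$ is the Dirac mass $\delta_0$. We write $D(a,R)$ for a disc and $D_R=D(0,R)$. The positive constants $C$ and $\delta$ may change from line to line.

Let $\Omega$ be $\D$ or $\C$. A \emph{weight} is a measure $\nu$ on $\Omega$ whose density is locally bounded above and away from zero, and for which $\HH=\mathrm{Hol}(\Omega)\cap L^2(\nu)$ is nonzero. If $F\in\HH$ and $F(a)=0$, then $F/(z-a)\in\HH$. Hence the kernel $K(z,w)$ of $\HH$ satisfies $K(z):=K(z,z)>0$. Put $k_z=K(\cdot,z)/K(z)^{1/2}$ and
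$$u(z,w)=\frac{|K(z,w)|^2}{K(z)K(w)},\qquad \mu=K\nu,\qquad B_z=|k_z|^2\nu=u(z,\cdot)\mu,\qquad \omega=dd^c\log K=g\,dA .$$
We call $\mu$ the Bergman measure. Each $B_z$ is a probability measure, and $B_z\le\mu$. The objects $u,\mu,B_z,\omega$ are natural under automorphisms. They are unchanged by a \emph{change of gauge} $\nu\mapsto e^h\nu$ with $h$ harmonic, which replaces $K(z)$ by $e^{-h(z)}K(z)$. We recall that
\begin{equation}\label{ext}
|F'(z)|^2\le K(z)g(z)\|F\|^2\qquad(F\in\HH,\ F(z)=0).
\end{equation}
If $dd^c\varphi$ is balanced with $\varepsilon\equiv c$, then the weight $\nu=e^{-\varphi}dd^c\varphi$ has $\omega=dd^c\varphi$ and
\begin{equation}\label{bal}
\mu=c\,\omega .
\end{equation}

Let $\PP_N$ be the space of polynomials of degree less than $N$. We write $K_N,\mu_N,B_{N,z}$ for the above objects when $\HH$ is replaced by $\PP_N$. Let $h_N$ be the least squared norm of a monic polynomial of degree $N$.

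\begin{Lemma}\label{jensen}
Let $\nu\ne0$ be a measure with bounded density and compact support. Then
\begin{equation}\label{J1}
\log\frac{K_{N+1}(z')}{K_{N+1}(z)}\ge\int\log\Big|\frac{w-z'}{w-z}\Big|^2d(\mu_{N+1}-B_{N+1,z})(w).
\end{equation}
If $\nu$ is supported in $\overline\D$, then also
\begin{equation}\label{J2}
0\le\log\big(h_NK_{N+1}(0)\big)-\int\log|w|^2d\mu_N\le-\int\log|w|^2dB_{N+1,0}.
\end{equation}
\end{Lemma}

\begin{proof}
The Gram determinant of $1,\dots,w^{N-1}$ in $L^2(\sigma)$ is $Z(\sigma)=\frac1{N!}\int\prod_{i<k}|w_i-w_k|^2d\sigma^{\otimes N}$. The corresponding probability measure on $\C^N$ has one-point intensity $\mu_N^\sigma$, the Bergman measure of $\PP_N\subset L^2(\sigma)$. Jensen's inequality therefore gives
$$\log Z(\sigma')\ge\log Z(\sigma)+\int\log\frac{d\sigma'}{d\sigma}\,d\mu_N^\sigma .$$
Let $\sigma_z=|w-z|^2\nu$. Multiplication by $w-z$ maps $\PP_N\subset L^2(\sigma_z)$ isometrically onto the subspace of $\PP_{N+1}\subset L^2(\nu)$ vanishing at $z$. Hence
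$$Z(\sigma_z)=h_NK_{N+1}(z)Z(\nu),\qquad \mu_N^{\sigma_z}=\mu_{N+1}-B_{N+1,z}.$$
Apply the inequality to the pairs $(\sigma_z,\sigma_{z'})$, $(\nu,\sigma_0)$ and $(\sigma_0,\nu)$. For the last pair use $\mu_{N+1}\ge\mu_N$.
\end{proof}

On $\D$ we use the notation
$$\rho=-\log(1-|z|^2),\qquad \tau=dd^c\rho=\frac{dA}{(1-|z|^2)^2},\qquad G(z,w)=\log\Big|\frac{1-z\bar w}{z-w}\Big|^2 .$$

\begin{Theorem}\label{theta}
Let $\nu$ be a weight on $\Omega$.

$(i)$ There is $\Theta\in C^1(\Omega)$ with $dd^c\Theta=\omega-\mu$ and
\begin{equation}\label{harn}
\Theta(z)-\Theta(z')\le\int\log\Big|\frac{w-z'}{w-z}\Big|^2dB_z(w).
\end{equation}
Moreover $\partial\Theta=-\mathcal C$, where $\mathcal C(z)=\int(z-w)^{-1}dB_z(w)$.

$(ii)$ If $\Omega=\D$, there is $\Theta_*\in C^1(\D)$ with
$$dd^c\Theta_*=\omega-\mu-\tau,\qquad 0\le\Theta_*(z)\le\int G(z,w)\,dB_z(w).$$
\end{Theorem}

\begin{proof}
$(i)$ Exhaust $\Omega$ by discs $\Omega_j\Subset\Omega$. By normal families, the kernels of $\nu|_{\Omega_j}$ converge to $K$. Polynomials are dense in the Bergman space of $\nu|_{\Omega_j}$. So we can choose $N_j$ such that
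\begin{equation}\label{approx}
\text{the kernels of }\PP_{N_j}\subset L^2(\nu|_{\Omega_j})\text{ converge to }K(z,w)\text{ locally uniformly.}
\end{equation}
The corresponding measures $B_z$ then converge in total variation, with locally bounded densities.

By \eqref{J1}, the functions $\Theta_j=\log K_{N_j}-\int\log|\cdot-w|^2d\mu_{N_j}(w)$ satisfy the analogue of \eqref{harn}. Thus $\Theta_j-\Theta_j(0)$ is locally bounded. The Laplacians converge locally uniformly, so a subsequence converges in $C^1_{\rm loc}$ to the required function. Since \eqref{harn} is an equality at $z'=z$, differentiation in $z'$ gives $\partial\Theta=-\mathcal C$.

$(ii)$ First let $\nu=e^{-v}dA$, with $v$ bounded and compactly supported. A superscript $0$ will refer to $v=0$, for which $\mu^0=\tau$. In the normalized monomial basis of $L^2(dA)$, the Gram matrix for $\nu$ is $I+A$, where $A$ is of trace class and $I+A\ge\delta I$. Let $A_N$ be its finite sections. Then
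$$(N+1)h_N=\frac{\det(I+A_{N+1})}{\det(I+A_N)}\to1 .$$
The trace norms of $(I+A_N)^{-1}-I$ are bounded, so the measures $\mu_N-\mu_N^0$ have bounded total variation. Their densities converge locally uniformly to that of $\mu-\tau$. Also $-\int\log|w|^2d\mu_N^0=\sum_{k=1}^N1/k$. With Euler's constant $\gamma$, define
$$\Theta_*(z)=\gamma+\log\big((1-|z|^2)^2K(z)\big)+\int G(z,w)\,d(\mu-\tau)(w).$$
This function has the required Laplacian. Since $G(0,\cdot)$ vanishes on $\partial\D$, the limit of \eqref{J2} is the required inequality at $z=0$. If $m\in\mathrm{Aut}(\D)$, replacing $v$ by $v\circ m$ replaces $\Theta_*$ by $\Theta_*\circ m$. So the inequality holds everywhere.

For a general weight, let $\nu_j$ equal $\nu$ on $\Omega_j$ and $\epsilon_jdA$ elsewhere. If $\epsilon_j\to0$ fast enough, the kernels of $\nu_j$ converge to $K$, again by density of polynomials. The first case applies to $\nu_j/\epsilon_j$, and we pass to the limit as in $(i)$.
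\end{proof}

For solutions of \eqref{bal} we obtain a Schwarz lemma.

\begin{Lemma}\label{schwarz}
Suppose that $\mu=c\,\omega$ with $c\neq1$. If $D(a,R)\subset\Omega$, then $\mu(D(a,R/2))\le C$, where $C$ depends only on $c$.
\end{Lemma}

\begin{proof}
We may assume that the disc is relatively compact in $\Omega$, and rescale it to $D_1$. Let $t+2b\le1$ and $0<\epsilon\le b$. Since $B_z\le\mu$,
$$|\mathcal C(z)|\le\frac1\epsilon+\int_{|w-z|<\epsilon}\frac{d\mu(w)}{|z-w|}.$$
Choose $\chi\ge0$ equal to $1$ on $D_t$, supported in $D_{t+b}$, with $|\db\chi|\le1/b$. Theorem \ref{theta}$(i)$ gives
$$|c^{-1}-1|\,\mu(D_t)\le\Big|\int\mathcal C\,\db\chi\,dA\Big|\le\frac1b\Big(\frac1\epsilon+2\epsilon\,\mu(D_{t+2b})\Big).$$
Taking $\epsilon$ to be a small multiple of $b$, we get $\mu(D_t)\le\frac18\mu(D_{t+2b})+Cb^{-2}$. Iterate along $t_k=1-2^{-k}$, using $\mu(D_1)<\infty$.
\end{proof}

\section{The reproducing kernel of a bounded perturbation of a standard weight on the disc}

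Put
$$\Delta=(1-|z|^2)^2\partial\db,\qquad s(z,w)=\frac{(1-|z|^2)(1-|w|^2)}{|1-z\bar w|^2}.$$
Then $dd^cF=(\Delta F)\tau$ and $G=-\log(1-s)$. We identify an integral operator with its kernel with respect to $\tau$. For a measure $\sigma$ we write $G\sigma=\int G(\cdot,w)d\sigma(w)$. A kernel is \emph{invariant} if it is a function of $s$. Invariant kernels commute.

Fix $\alpha>1$. The weight $\nu_\alpha=(\alpha-1)(1-|z|^2)^\alpha\tau$ has kernel $K_\alpha(z,w)=(1-z\bar w)^{-\alpha}$ and Bergman measure $(\alpha-1)\tau$. In this section $\nu=e^{-v}\nu_\alpha$, where $v$ is real and bounded. Constants depend only on $\alpha$ and on a bound for $\|v\|_\infty$. We have $K(z)\asymp K_\alpha(z)$ and $\mu\asymp\tau$. All constructions below are natural under $v\mapsto v\circ m$ for $m\in\mathrm{Aut}(\D)$. We use the standard estimate \cite[Theorem 1.7]{HKZ}
\begin{equation}\label{FR}
\int_\D\frac{(1-|w|^2)^a}{|1-z\bar w|^{2+a+b}}\,dA(w)\le C(1-|z|^2)^{-b}\qquad(a>-1,\ b>0).
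\end{equation}

It is essential that the exponent in the next lemma exceeds $1$. The proof adapts the sectoriality argument of Helson--Szeg\H o \cite{HS}.

\begin{Lemma}\label{decay}
There is $\beta\in(1,2)$ such that $u(z,w)\le Cs(z,w)^\beta$.
\end{Lemma}

\begin{proof}
It suffices to estimate $u(0,a)$. Let $\theta(\zeta)=\arg(1-\bar a\zeta)\in(-\frac\pi2,\frac\pi2)$, and let $P$ be the orthogonal projection of $L^2(\nu)$ onto $\HH$. We claim that
\begin{equation}\label{below}
\|P(e^{i\theta}F)\|\ge\delta\|F\|\qquad(F\in\HH).
\end{equation}
The signed hyperbolic distance from $1-\bar a\zeta$ to the real axis in the right half-plane is $\mathrm{artanh}\sin\theta$. By the Schwarz--Pick lemma, the function $\psi=\tanh(L^{-1}\mathrm{artanh}\sin\theta)$ is therefore $L^{-1}$-Lipschitz in the hyperbolic metric of $\D$. Here $L\geq1$.

Let $P_\alpha$ be the Bergman projection of $\nu_\alpha$, and fix $\alpha'\in(1,\alpha)$. Transferred to $L^2(\tau)$, the commutator $[\psi,P_\alpha]$ has a kernel bounded by $CL^{-1}s^{\alpha'/2}$. Schur's test with the function $(1-|w|^2)^{1/2}$, together with \eqref{FR}, gives
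$$\|\psi F-P_\alpha(\psi F)\|\le CL^{-1}\|F\|\qquad(F\in\HH).$$
Now let $\|F\|=1$ and $\epsilon=\|P(e^{i\theta}F)\|$. Pairing $e^{i\theta}F$ with $F$ and with $\psi F$, we find
$$\int\cos\theta\,|F|^2d\nu\le\epsilon,\qquad\int\psi\sin\theta\,|F|^2d\nu\le C\epsilon+CL^{-1}.$$
The function $\psi\sin\theta$ is nonnegative and tends to $1$ as $\cos\theta\to0$. Hence $\psi\sin\theta+C_L\cos\theta\ge\frac12$. A large fixed $L$ gives \eqref{below}.

For $\beta>1$ close to $1$, \eqref{below} remains true for $e^{i\beta\theta}$, with $\delta/2$ in place of $\delta$. Let $h=(1-\bar a\zeta)^{-\beta/2}$. Then $P(e^{i\beta\theta}hk_0)=P(\bar hk_0)=k_0$, so $\|hk_0\|\le C$. Evaluation at $a$ gives $|h(a)|^2u(0,a)\le C$.
\end{proof}

Put $Q=s^{\beta-1}G$. This is an integrable invariant kernel, and $s^\beta\le Q\le G$.

\begin{Lemma}\label{pot}
Let $\sigma$ be a signed measure which annihilates bounded harmonic functions, with $|\sigma|\le\delta_z+Q(z,\cdot)\tau$. Then $|G\sigma|\le CQ(z,\cdot)$. If $F\in C^2(\D)$ and $F,\Delta F$ are bounded, then
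$$\Big|\int F\,d\sigma\Big|\le C\,(Q|\Delta F|)(z).$$
\end{Lemma}

\begin{proof}
Take $z=0$. The bound for $G\sigma(\zeta)$ is immediate when $|\zeta|\le\frac12$. For $|\zeta|>\frac12$ put $d=1-|\zeta|^2$ and $h(w)=d(1-|\zeta w|^2)|1-\bar\zeta w|^{-2}$. This function is bounded and harmonic. We have $0\le G-s\le s^2(1+G)$ and $h(w)-s(\zeta,w)=d^2|w|^2|1-\bar\zeta w|^{-2}$. Hence
$$|G(\zeta,w)-h(w)|\le Cd^2\,\frac{1+G(\zeta,w)}{|1-\bar\zeta w|^2}.$$
Integrate against $|\sigma|$. The unit hyperbolic discs about $0$ and $\zeta$ contribute $O(d^\beta)$, and so does the rest, by \eqref{FR}. This proves the first claim.

For $F_t(w)=F(tw)$ with $t<1$, the function $F_t+G\Delta F_t$ is bounded and harmonic. Thus $\int F_t\,d\sigma=-\int(G\sigma)\Delta F_t\,d\tau$. Since $|\Delta F_t|\le\|\Delta F\|_\infty$, we may let $t\to1$.
\end{proof}

For bounded $F$ define
$$B^vF(z)=\int F\,dB_z,\qquad E^vF(z)=\int G(\delta_\zeta-B_\zeta)(z)\,F(\zeta)\,d\mu(\zeta).$$
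Put $\overline B=\int_0^1B^{tv}dt$ and $\overline E=\int_0^1E^{tv}dt$.

\begin{Lemma}\label{ops}
$(i)$ The kernels of $B^v$ and $E^v$ are bounded by $CQ$. If $v_j\to v$ boundedly almost everywhere, then for each $z$ these kernels converge almost everywhere in the second variable.

$(ii)$ $dd^cE^vF=(B^vF-F)\mu$.

$(iii)$ $B^vh=E^vh=h$ for every bounded harmonic function $h$.

$(iv)$ $\log(K/K_\alpha)=\overline Bv$ and $\mu=(\alpha-1)\tau+dd^c\overline Ev$.
\end{Lemma}

\begin{proof}
The reproducing property gives $B^vh=h$ for harmonic polynomials. By bounded pointwise approximation this holds for all bounded harmonic $h$. So Lemmas \ref{decay} and \ref{pot} give the bounds in $(i)$. They also show that $E^vF$ is bounded and continuous.

Let $\mathcal T$ be the Toeplitz operator with symbol $e^{-v}$ on the Bergman space of $\nu_\alpha$. Then
\begin{equation}\label{toep}
K(\cdot,w)=\mathcal T^{-1}K_\alpha(\cdot,w).
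\end{equation}
If $v_j\to v$ as in $(i)$, these operators and their inverses converge strongly. This and dominated convergence prove the rest of $(i)$.

For a test function $\chi$ we have $\int G(\delta_\zeta-B_\zeta)\,dd^c\chi=B^v\chi(\zeta)-\chi(\zeta)$. Since $B^v$ is symmetric with respect to $\mu$, $(ii)$ follows.

We next prove $E^vh=h$. The kernel $E^0$ is invariant, so $E^0h=ah$ with $a=(\alpha-1)\int G(\delta_0-\nu_\alpha)\,d\tau$. Decomposing $\nu_\alpha$ into circles and using Jensen's formula, we get $a=(\alpha-1)\int\rho\,d\nu_\alpha=1$. Now let $v$ have compact support, and let $h$ be a harmonic polynomial. By $(ii)$, $E^vh$ is harmonic. With $m_z(w)=(z+w)/(1+\bar zw)$, part $(i)$ gives
$$E^vh(z)=E^{v\circ m_z}(h\circ m_z)(0)\to h(\xi)\qquad(z\to\xi\in\partial\D).$$
Thus $E^vh=h$. The general case follows by approximation, using $(i)$.

Finally, let $K_t,\mu_t$ belong to $e^{-tv}\nu_\alpha$. Differentiating \eqref{toep} gives $\partial_t\log K_t=B^{tv}v$. Therefore $\partial_t\mu_t=(B^{tv}v-v)\mu_t=dd^cE^{tv}v$. Integration in $t$ proves $(iv)$.
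\end{proof}

A subscript $+$ will indicate that $\alpha$ is replaced by $\alpha+1$. We use the same $\beta$ for both values. Let $\mathcal L=(1-\Delta/\alpha)B^0$.

\begin{Lemma}\label{linear}
$(i)$ $B^0-\alpha E^0+(\alpha-1)E^0_+=0$.

$(ii)$ There is an integrable invariant kernel $\kappa$ such that $-\Delta\mathcal L=\kappa(1-\mathcal L)$ on bounded functions.
\end{Lemma}

\begin{proof}
We have $B^0=(\alpha-1)s^\alpha$ and $\Delta s^\alpha=\alpha(\alpha-1)s^\alpha-\alpha^2s^{\alpha+1}$. So $\Delta B^0=\alpha(\alpha-1)(B^0-B_+^0)$. By Lemma \ref{ops}, the operator in $(i)$ sends a bounded function of compact support to a harmonic function which vanishes on $\partial\D$. This proves $(i)$.

The kernels $\mathcal L$ and $\Delta\mathcal L$ are invariant and integrable. The $\lambda$-th power of the Poisson kernel is an eigenfunction of $\Delta$ with eigenvalue $\lambda(\lambda-1)$. The corresponding eigenvalue of $\mathcal L$, that is, its spherical transform, is
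$$b(\lambda)=\Big(1+\frac{\lambda(1-\lambda)}\alpha\Big)\frac{\Gamma(\alpha-1+\lambda)\Gamma(\alpha-\lambda)}{\Gamma(\alpha-1)\Gamma(\alpha)}.$$
This function is holomorphic for $1-\alpha<\mathrm{Re}\,\lambda<\alpha$, satisfies $b(1-\lambda)=b(\lambda)$, and decays exponentially. Also $b(0)=1$ and $b'(0)=\frac1\alpha-\frac1{\alpha-1}\ne0$. For $a>0$ and real $t$,
$$\frac{\Gamma(a)^2}{|\Gamma(a+it)|^2}=\prod_{k\ge0}\Big(1+\frac{t^2}{(a+k)^2}\Big)\ge1+\frac{t^2}a .$$
It follows that
$$|b(it)|^2\le\frac{(1+t^2/\alpha)^2+t^2/\alpha^2}{(1+t^2/\alpha)(1+t^2/(\alpha-1))}<1\qquad(t\ne0).$$
By the maximum principle, the only zeros of $1-b$ in $0\le\mathrm{Re}\,\lambda\le1$ are the simple zeros $0$ and $1$. Hence $\lambda(1-\lambda)b/(1-b)$ is holomorphic and exponentially decreasing in a wider strip, and is symmetric under $\lambda\mapsto1-\lambda$. Every function with these three properties is the spherical transform of an integrable invariant kernel, by the $L^1$ Schwartz isomorphism theorem (see \cite{An}). Call this kernel $\kappa$. The spherical transform is multiplicative and injective on such kernels, so $(ii)$ follows.
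\end{proof}

\section{The proof of Theorem \ref{disc}}

The following inequality is an equality for each $\nu_\alpha$.

\begin{Lemma}\label{sharp}
Let $\nu$ be any weight on $\D$, and write $\omega=x\tau$. Let $\mu_+$ be the Bergman measure of $(1-|z|^2)\nu$. Then $x>1$ and $\mu_+\ge\frac{x}{x-1}\,\mu$.
\end{Lemma}

\begin{proof}
An automorphism changes the factor $1-|z|^2$ only by a gauge, so we may work at $z=0$. By \eqref{ext}, $1>\|zk_0\|^2\ge1/x(0)$. Thus the squared norm of $k_0$ for the new weight is at most $1-1/x(0)$. The new kernel at $0$ is therefore at least $K(0)/(1-1/x(0))$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{disc}]
The stated metrics are balanced with the stated value of $\varepsilon$, by the formula for $K_\alpha$. Conversely, suppose that $\mu=c\,\omega$ and $\omega=x\tau$.

\smallskip
(1) \emph{The weight is a bounded perturbation of a standard weight.} Theorem \ref{theta}$(ii)$ gives
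$$\Delta(\Theta_*+\rho)=(1-c)x .$$
Since $\Theta_*+\rho\ge\rho$ tends to $+\infty$ at the boundary, it is not superharmonic. So $c<1$, and we put $\alpha=1/(1-c)>1$. The sub-mean value inequality on $D_{1/4}$, the bound $B_z\le\mu$ and Lemma \ref{schwarz} give
$$\Theta_*(0)\le C+C\int_{D_{1/4}}\int_{D_{1/2}}G(z,w)\,d\mu(w)\,dA(z)\le C .$$
The same argument applies after any automorphism, so $\Theta_*$ is bounded.

The function $\log K-\alpha(\rho+\Theta_*)$ is harmonic. After a change of gauge we thus have $K=e^fK_\alpha$ on the diagonal, with $f$ bounded. Cauchy's estimates bound $x(0)$ in terms of $\|f\|_\infty$, and by invariance $x\le C$. Also $x>1$ by Lemma \ref{sharp}. Since $\nu=c\,\omega/K$, we obtain
\begin{equation}\label{v}
\nu=e^{-v}\nu_\alpha,\qquad v=f-\log(1+y),\qquad y:=\frac x\alpha-1=\frac{\Delta f}\alpha .
\end{equation}
Here $v$ and $\log(1+y)$ are bounded. We have to prove that $y=0$.

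\smallskip
(2) \emph{Choice of gauge.} By Lemma \ref{ops}$(iv)$, $f=\overline Bv$ and $\Delta\overline Ev=cx-(\alpha-1)=c\Delta f$. Hence $h=\alpha\overline Ev-(\alpha-1)f$ is bounded and harmonic, and
$$f-h=\alpha(\overline B-\overline E)\big(f-\log(1+y)\big).$$
The operator $\overline B-\overline E$ annihilates bounded harmonic functions. So Lemma \ref{pot} gives $|f-h|\le CQ|y|$. We now replace $\nu$ by $e^h\nu$, which subtracts $h$ from $f$ and $v$. Then \eqref{v} still holds, and in addition
\begin{equation}\label{vy}
|v|\le C(|y|+Q|y|).
\end{equation}

\smallskip
(3) \emph{A bounded subharmonic function.} Put
$$W=\Lambda v,\qquad \Lambda=\overline B-\alpha\overline E+(\alpha-1)\overline E_+ .$$
The function $W$ is bounded. Lemmas \ref{ops}$(iv)$ and \ref{sharp}, with $c=(\alpha-1)/\alpha$, give
\begin{equation}\label{key}
\Delta W\ge(x-\alpha)-\alpha(cx-\alpha+1)+(\alpha-1)\Big(\frac{cx^2}{x-1}-\alpha\Big)=\frac{(x-\alpha)^2}{\alpha(x-1)}\ge\delta y^2 .
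\end{equation}
By the Riesz decomposition, $W=h_1-G\Delta W$ with $h_1$ bounded and harmonic. In particular
$$p:=G(y^2)$$
is a bounded Green potential. Its means over the circles $|z|=t$ tend to $0$ as $t\to1$. Since $p$ is superharmonic, $\kappa'p\le Cp$ for every nonnegative integrable invariant kernel $\kappa'$. From \eqref{vy} we get $v^2\le C(y^2+Qy^2)$, and therefore
\begin{equation}\label{Gv}
G(v^2)\le C(p+Qp)\le Cp .
\end{equation}
Thus $|W|\le CQ|v|\le C(Qv^2)^{1/2}\le Cp^{1/2}$. The circular means of $|h_1|\le|W|+G\Delta W$ tend to $0$, so $h_1=0$. Now \eqref{key} gives
\begin{equation}\label{pW}
p\le C|W| .
\end{equation}

\smallskip
(4) \emph{A quadratic bound for $v$.} Let $N=B^0(v^2)$. By \eqref{Gv}, $N\le Cp$ and $GN=B^0G(v^2)\le Cp$. We claim that
\begin{equation}\label{quad}
y^2\le CN,\qquad |v-\mathcal Lv|\le CN .
\end{equation}
It suffices to prove this at $0$. In \eqref{toep} write $\mathcal T=1-X$, so that $\mathcal T^{-1}=1+X+X\mathcal T^{-1}X$. Then $e^f=1+B^0v+\widetilde A$. Here $\widetilde A$ is the Berezin symbol, for the weight $\nu_\alpha$, of the operator
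$$A=X\mathcal T^{-1}X+(\text{the Toeplitz operator with symbol }1-e^{-v}-v).$$
The value, gradient and Laplacian of $\widetilde A$ at $0$ are fixed linear combinations of the numbers $\langle Az^i,z^k\rangle$ with $i,k\in\{0,1\}$. These numbers are $O(\int v^2d\nu_\alpha)=O(N(0))$. In the same way, the value, gradient and Laplacian of $B^0v$ are $O(N^{1/2})$. Since $f$ and $N$ are bounded, taking logarithms gives
$$f=B^0v+O(N),\qquad \alpha y=\Delta f=\Delta B^0v+O(N).$$
Together with \eqref{v}, this proves \eqref{quad}.

Put $Y=v-\mathcal Lv$. By Lemma \ref{linear}$(ii)$, $-\Delta(v-Y)=\kappa Y$. Moreover $|Y|+|G\kappa Y|\le Cp$. So $v-Y-G\kappa Y$ is harmonic. It is $O(p^{1/2})$ by \eqref{vy} and \eqref{quad}, and hence it vanishes. We conclude that
\begin{equation}\label{vp}
|v|\le Cp .
\end{equation}

\smallskip
(5) \emph{Conclusion.} Suppose that $y\not\equiv0$. Then $p>0$, and there are automorphisms $m_j$ such that $p_j=p\circ m_j$ satisfies $p_j(0)\to0$. By \eqref{quad}, $0\le-\Delta p\le Cp$. Harnack's inequality for equations with a bounded potential gives $p_j\le C_t\,p_j(0)$ on $D_t$ for each $t<1$. By \eqref{vp}, $v\circ m_j\to0$ boundedly and pointwise.

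Let $\Lambda_j$ be the kernel $\Lambda$ formed from $v\circ m_j$. By Lemmas \ref{ops}$(i)$ and \ref{linear}$(i)$, $|\Lambda_j|\le CQ$ and $\Lambda_j(0,\cdot)\to0$ in $L^1(\tau)$. The circular means of $p_j$ are at most $p_j(0)$. So \eqref{pW} and \eqref{vp} give
$$p_j(0)\le C\int|\Lambda_j(0,\cdot)|\,p_j\,d\tau\le C\,p_j(0)\Big(C_t\int|\Lambda_j(0,\cdot)|\,d\tau+\int_{\D\setminus D_t}Q(0,\cdot)\,d\tau\Big).$$
Divide by $p_j(0)$, let $j\to\infty$, and then let $t\to1$. This is a contradiction. Hence $y=0$ and $\omega=\alpha\tau$.
\end{proof}

\section{The proof of Theorem \ref{plane}}

The main case is $c=1$. In the five lemmas below, $\nu$ is a weight on $\C$ with $\mu=\omega=g\,dA$ and $g>0$. This class of weights is invariant under affine maps, and the constants are uniform over the class. Put
$$r=g^{-1/2},\qquad d\Pi(z,w)=u(z,w)\,d\mu(z)\,d\mu(w),\qquad \mathbf e=\frac{w-z}{|w-z|}.$$
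The measure $\Pi$ is symmetric, with marginals $\mu$.

\begin{Lemma}\label{ward}
We have $\mathcal C\equiv0$. Consequently, for every complex function $X\in C_c^1(\C)$,
\begin{equation}\label{stat}
\iint\frac{X(z)-X(w)}{z-w}\,d\Pi=0 .
\end{equation}
\end{Lemma}

\begin{proof}
The function $\Theta$ of Theorem \ref{theta} is harmonic. By \eqref{harn} with $z=0$, it is bounded below by $-C'-2\log(1+|\cdot|)$ for some $C'$. So it is constant, and $\mathcal C=0$. The integral in \eqref{stat} equals $2\int X\mathcal C\,d\mu$.
\end{proof}

\begin{Lemma}\label{geom}
We have $|\nabla r|\le C$ and $r|\nabla^2r|\le C$. There is $\delta_1>0$ such that $u(z,w)\ge\frac12$ and $\frac12\le g(w)/g(z)\le2$ whenever $|w-z|\le2\delta_1r(z)$.
\end{Lemma}

\begin{proof}
The function $d(z,w)=\arccos u(z,w)^{1/2}$ is the Fubini--Study distance between the lines through $k_z$ and $k_w$. It satisfies $|\nabla_wd|\le g(w)^{1/2}$. Where $d(z,\cdot)<\pi/2$, we have $\tan d(z,\cdot)=\|Y\|$ and $\mu=dd^c\log(1+\|Y\|^2)$ for a holomorphic Hilbert space valued function $Y$ with $Y(z)=0$. Suppose that $t<\pi/2$ and that the component $V$ of $\{d(z,\cdot)<t\}$ containing $z$ is bounded. Then we have Lelong's inequality
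\begin{equation}\label{lelong}
\mu(V)\ge\sin^2t .
\end{equation}
Indeed, for regular values $t$, Stokes' formula gives $\mu(V)=\sin^2t\int_Vdd^c\log\|Y\|^2$, and the last integral is at least $1$.

Translate a given point to $0$, and dilate so that $\max_{\overline\D}g=1$. In a gauge defined on $\D$ we have $\log K=-G\omega$. In this gauge $e^{-1}\le K\le1$ and $\nu\le e\,dA$ on $\D$. Cauchy's estimates bound the derivatives of $g$ at $0$. So the whole lemma follows once we prove $g(0)\ge\delta$.

Suppose that $g_j(0)\to0$ for a sequence of weights normalized in this way. Put $d_j=d_j(0,\cdot)$. If $F\in\HH$ and $F(0)=0$, then $\|F/z\|\le C\|F\|$, by the maximum principle on $D_{1/2}$. The function $F/z-F'(0)k_0/k_0(0)$ again vanishes at $0$. By \eqref{ext} and induction, $|F^{(n)}(0)|\le C_ng_j(0)^{1/2}\|F\|$ for every $n$. Also $|F|\le\|F\|$ on $\D$. The supremum of $|F(w)|^2/\|F\|^2$ over such $F$ is $K(w)\sin^2d_j(w)$. Hence $d_j\to0$ locally uniformly on $\D$.

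Pass to a subsequence along which the measures $B_0^j$ converge vaguely to a measure $B$. Fix a small absolute constant $\epsilon_0$, and let $\Sigma$ be the finite set of atoms of $B$ of mass at least $\epsilon_0$. Let $\Omega_0\supset\D$ be the largest connected open set on which $d_j\to0$ locally uniformly.

Suppose that $a\in\partial\Omega_0\setminus\Sigma$. Choose $b<1$ with $B_0^j(D(a,2b))<\epsilon_0$ for large $j$ and $0\notin\overline{D(a,2b)}$. We have $|\nabla\min(d_j,1)|^2dA\le CB_0^j$. So $\min(d_j,1)$ oscillates by less than $\frac1{10}$ on some circle about $a$ with radius in $(b,2b)$. A fixed path in $\Omega_0$ crosses all these circles, so $d_j<\frac15$ on this circle for large $j$. If $d_j(z)=\frac12$ at a point inside the circle, then \eqref{lelong} with $t=\frac14$ gives
$$B_0^j(D(a,2b))\ge\cos^2\tfrac34\,\sin^2\tfrac14>\epsilon_0,$$
which is false. Thus $d_j<\frac12$ on $D(a,b)$. There the subharmonic functions $\log\tan d_j$ are bounded above and tend to $-\infty$ on an open subset. So they tend to $-\infty$ locally uniformly, which contradicts $a\in\partial\Omega_0$.

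It follows that $\Omega_0\supset\C\setminus\Sigma$. On $\Omega_0$ we have $g_j\to0$ locally uniformly, by Cauchy's estimates for $Y$. Hence $B$ is carried by $\Sigma$. Also $\Sigma\ne\emptyset$, because $\max_{\overline\D}g_j=1$. For $z\notin\Sigma$, the total variation of $B_z^j-B_0^j$ tends to $0$, and $B_z^j\le g_jdA$. Lemma \ref{ward} now gives
$$\sum_{a\in\Sigma}\frac{B(\{a\})}{z-a}=0\qquad(z\notin\Sigma),$$
which is impossible.
\end{proof}

Put
$$g_0=\frac1{(1+|z|^2)^2},\qquad U=\frac r{1+|z|^2},\qquad J=\frac12+\frac{\partial\db\log g}{4g}=\frac12-\frac12\partial(r\db r)+|\partial r|^2 .$$
The function $J$ does not depend on the coordinate. It is bounded by Lemma \ref{geom}.

\begin{Lemma}\label{sphere}
We have $J\ge0$, and with $\Xi=(1+U^2)\big((1+U^2)(J+U^2)+r^2|\partial U|^2\big)$,
\begin{equation}\label{var}
\iint\frac{|z-w|^2}{(1+|z|^2)(1+|w|^2)}\,d\Pi\le1,
\end{equation}
\begin{equation}\label{cacc}
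\int\frac{|\partial U|^2}{\Xi}\,dA\le\int U^2g_0\,dA .
\end{equation}
\end{Lemma}

\begin{proof}
We first work with one of the spaces $\PP_N\subset L^2(\nu|_{\Omega_j})$ in \eqref{approx}, with $N\geq3$. Thus $K,u,B_z,r,U,J$ refer for the moment to this space. Let $\mu'$ be the Bergman measure of $\PP_{N-1}$ for the measure $(1+|w|^2)\nu|_{\Omega_j}$. Counting dimensions gives
\begin{equation}\label{one}
\int d(\mu_N-\mu')=1 .
\end{equation}
Fix $z\in\Omega_j$, and let $\zeta=(w-z)/(1+\bar zw)$. Then $(1+|z|^2)(1+|w|^2)=|1+\bar zw|^2(1+|\zeta|^2)$. Therefore
$$\frac{d\mu_N}{d\mu'}(z)=\min\big\{\|F\|^2+\|\zeta F\|^2:\ F,\zeta F\in\PP_N,\ F(z)=k_z(z)\big\}.$$
We bound this minimum in two ways. The Cauchy--Schwarz inequality applied to $\langle F,k_z\rangle=1$ gives
\begin{equation}\label{b1}
1-\frac{d\mu'}{d\mu_N}(z)\ge\int\frac{|\zeta|^2}{1+|\zeta|^2}\,dB_z .
\end{equation}

For the second bound, let $X$ be the coefficient of $\omega$ in the coordinate $\zeta$. Write $F/k_z=a_0+a_1\zeta+a_2\zeta^2+\cdots$. The kernel of these quotients equals $1/u(z,\cdot)$ on the diagonal. Modulo $\zeta^3$ and $\bar\zeta^3$, its expansion is
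$$1+X|\zeta|^2+\mathrm{Re}\,(X_\zeta\zeta^2\bar\zeta)+\big(\tfrac14X_{\zeta\bar\zeta}+\tfrac12X^2\big)|\zeta|^4,$$
with coefficients evaluated at $0$. Put $\gamma=X_\zeta/(2X)$. The functionals $a_0$, $a_1$ and $a_2-\gamma a_1$ are then orthogonal, with squared norms $1$, $X$ and $JX^2$. In particular $J>0$. Bessel's inequality for $F$ and for $\zeta F$ gives
$$\|F\|^2+\|\zeta F\|^2\ge1+\frac{|a_1|^2}X+\frac1X+\frac{|a_1-\gamma|^2}{JX^2}\ge1+\frac1X+\frac{|\gamma|^2}{X+JX^2}.$$
The change of coordinate preserves $g_0dA$. So $X=U^{-2}$ and $|\gamma|^2=|\partial U|^2/(g_0U^2)$ at $z$. Hence
\begin{equation}\label{b2}
1-\frac{d\mu'}{d\mu_N}\ge1-\Big(1+U^2+\frac{r^2|\partial U|^2}{J+U^2}\Big)^{-1}=\frac{U^2}{1+U^2}+\frac{r^2|\partial U|^2}{\Xi}.
\end{equation}
Integrate \eqref{b1} and \eqref{b2} against $\mu_N$, use \eqref{one}, and pass to the limit by Fatou's lemma. The first inequality gives \eqref{var}. The second gives \eqref{cacc}, because $\mu=g\,dA$, $gU^2=g_0$ and $\int g_0\,dA=1$.
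\end{proof}

We next read \eqref{stat} as the equilibrium equation of a positive stress tensor. The barrier argument below is familiar for adjoint solutions of elliptic equations \cite{FS}. The determinant bound is the planar case of compensated integrability \cite{Se}.

\begin{Lemma}\label{doub}
$(i)$ The measure $\mu$ is doubling. On every disc, the mean of $g^2$ is at most $C$ times the square of the mean of $g$.

$(ii)$ There are $\eta\in(0,1)$ and $A>0$ such that, if $g(0)=1$, then $r(z)\le C(1+|z|)^{1-\eta}$, $g(z)\le C(1+|z|)^A$, and $\mu(D_R)\ge\delta R^\eta$ for $R\ge1$.

$(iii)$ Let $T(z)=\int\mathbf e^2\,dB_z(w)$. For $X\in C_c^\infty(\D)$,
$$\Big|\int\partial X\,d\mu\Big|\le C_X\Big(\int_\D|T|\,d\mu+1+\mu(D_2)^{1/2}\Big).$$
\end{Lemma}

\begin{proof}
Write $z_t=z+t(w-z)$. Let $\chi$ be Lipschitz and supported in $\overline\D$. We claim that
\begin{equation}\label{seg}
\iint\!\int_0^1|\chi(z_t)-\chi(z)|^2dt\,d\Pi\le C_\chi,\qquad\iint\!\int_0^1|\chi(z_t)-\chi(z)|\,dt\,d\Pi\le C_\chi\big(1+\mu(D_2)^{1/2}\big).
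\end{equation}
On $D_2\times D_2$ this follows from \eqref{var} and the Cauchy--Schwarz inequality. The pairs with $|z|\le1$ and $|w|\ge2$ have bounded $\Pi$-mass by \eqref{var}, and this controls the remaining terms $\chi(z)$. For the terms $\chi(z_t)$, consider the segments which meet $\overline\D$ and satisfy $2^k\le\max(|z|,|w|)<2^{k+1}$, where $k\ge1$. They have length at least $2^{k-1}$. By \eqref{var} at scale $2^k$, their $\Pi$-mass is at most $C$. On each of them, $\{t:z_t\in\overline\D\}$ has measure $O(2^{-k})$. Summation over $k$ proves \eqref{seg}.

The integrand in \eqref{stat} equals $\int_0^1(\partial X+\bar{\mathbf e}^2\db X)(z_t)\,dt$. So $(iii)$ follows from \eqref{seg}.

Regard $\mathbf e$ as a vector in $\mathbb R^2$. Define a measure $S$ with values in nonnegative symmetric matrices by
$$\int\chi\,dS=\iint\!\int_0^1\chi(z_t)\,\mathbf e\otimes\mathbf e\,dt\,d\Pi .$$
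The real part of \eqref{stat} says that $\mathrm{div}\,S=0$. Moreover
\begin{equation}\label{S}
\int\chi^2\,d(\mathrm{tr}\,S)\le2\int\chi^2d\mu+C_\chi,\qquad S\ge\delta I\,\mu .
\end{equation}
The first inequality follows from \eqref{seg}. For the second, use the variables $z_t$ and $w-z$, and keep only the pairs with $|w-z|\le\frac12\delta_1r(z_t)$. For these pairs the density of $\Pi$ is at least $g(z_t)^2/8$, by Lemma \ref{geom}.

Test $\mathrm{div}\,S=0$ with the gradient of $(1-|z|^2)_+^k$, where $k\geq3$. By \eqref{S},
$$\int\big((k-1)\delta|z|^2-1\big)(1-|z|^2)_+^{k-2}d\mu\le C_k .$$
A large fixed $k$ gives $\mu(D_{1/2})\le C(\mu(D_{1/4})+1)$. This holds at all centres and scales. A disc $D(z,R)$ with $R\ge\delta_1r(z)$ has mass at least $\delta$, and smaller discs are covered by Lemma \ref{geom}. So $\mu$ is doubling.

Since $S$ is symmetric, nonnegative and divergence free, it is the cofactor matrix of the Hessian of a convex function $\Psi$. By Poincar\'e's inequality and the interior gradient bound for convex functions, $\nabla\Psi(D_1)$ has diameter at most $C\,\mathrm{tr}\,S(D_2)$. The area of this set bounds the integral of the determinant of the absolutely continuous part of $S$. Hence $\int_{D_1}g^2dA\le C(\mu(D_3)+1)^2$. Together with doubling and Lemma \ref{geom}, this proves $(i)$.

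For a doubling measure on $\C$ there is $A_0$ with the following property: if $D'\subset D$ are discs whose radii have ratio $t$, then $\delta t^{A_0}\le\mu(D')/\mu(D)\le Ct^{1/A_0}$. The discs $D(0,\delta_1)$ and $D(z,\delta_1r(z))$ have mass comparable to $1$, and both lie in $D_{C(1+|z|)}$. This gives $(ii)$.
\end{proof}

\begin{Lemma}\label{iso}
If $0<q<\frac12$ and $|\nabla r|\le q$ on $D(z,\delta_1r(z))$, then $|T(z)|\le C(\log q)^{-2}$.
\end{Lemma}

\begin{proof}
We may assume that $z=0$, $g(0)=1$, and $\ell=\log(1/q)$ is large. Poisson's equation with polynomially bounded data has a polynomially bounded solution. By Lemma \ref{doub}$(ii)$ we can therefore choose a gauge with $|\log K|\le C(1+|z|)^{A_1}$, where $A_1\ge2$. The function
$$\Phi(z,\bar w)=K(z,0)K(0,w)e^{z\bar w}-K(z,w)K(0,0)$$
is entire. It is at most $\exp(CL^{A_1})$ on the bidisc of radius $L\ge1$.

On a fixed small bidisc, $\log K(z,w)$ is bounded and holomorphic in $(z,\bar w)$. Its mixed derivative is $1+O(q)$ on the totally real plane $w=z$. By the two constants theorem, it is $1+O(q^\delta)$ on a smaller bidisc. Integrating twice gives $\Phi=O(q^\delta)$ there. The three circles theorem now gives
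$$|\Phi|\le\exp\big(-\delta\ell/\log L+CL^{A_1}\big)\qquad(|z|,|w|\le L+1,\ L\ge2).$$
Take $L=\ell^{1/(2A_1)}$. By Cauchy's estimates, the function
$$u(0,w)e^{|w|^2}-1=\frac{\Phi(w,\bar w)}{K(w)K(0)}$$
is $O(e^{-\sqrt\ell})$ in $C^2(D_L)$. Since $g=-\partial\db\log u(0,\cdot)$ there, $B_0$ has density $e^{-|w|^2}(1+O(e^{-\sqrt\ell}))$ on $D_L$. Both $B_0$ and the radial measure $e^{-|w|^2}dA$ have mass $1$. So $|T(0)|\le C(e^{-\sqrt\ell}+e^{-L^2})\le C\ell^{-2}$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{plane}]
For the listed metrics, the monomials in $\HH_\varphi$ form an orthogonal basis, and summing the kernel gives the stated values of $\varepsilon$. Conversely, suppose that $\mu=c\,\omega$.

\smallskip
(1) \emph{The case $c\ne1$.} By Lemma \ref{schwarz}, $\dim\HH=\mu(\C)$ is finite, say $m+1$. Since $g>0$, we have $m\ge1$. Choose a nonzero $F\in\HH$ vanishing to order at least $m$ at $0$. Repeated division by $z$ shows that $\HH=F_0\PP_{m+1}$, where $F_0=F/z^m$. The function $F_0$ has no zeros, because $K>0$. After a change of gauge, $\HH=\PP_{m+1}$. Thus $\omega$ extends to a balanced metric on $(\mathbb P^1,\mathcal O(m))$. By uniqueness in the compact case \cite{AL}, it is the pull-back of $m\,dd^c\log(1+|z|^2)$ by a M\"obius map. Every M\"obius map is an affine map followed by a rotation of the sphere. So $(ii)$ holds.

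\smallskip
(2) \emph{The case $c=1$: the density at infinity.} Normalize $g(0)=1$. After dilation by a large $R$, the function $r$ becomes $r_R(z)=r(Rz)/R$. Let $U_R,J_R,\Xi_R$ be the corresponding functions. Lemmas \ref{geom} and \ref{doub}$(ii)$ give $U_R\le CR^{-\eta}$ and $r_R|\partial U_R|\le CU_R$. Hence
\begin{equation}\label{Xi}
\Xi_R=J_R+O(R^{-2\eta})\le C\quad\text{on }\C .
\end{equation}
By \eqref{cacc}, the mean of $|\nabla r|^2$ over $D_R$ is $O(R^{-2\eta})$. The formula for $J$ then shows that
\begin{equation}\label{half}
\Xi_R\to\tfrac12\quad\text{in the sense of distributions.}
\end{equation}

Let $q(z)$ be the supremum of $|\nabla r|$ on $D(z,\delta_1r(z))$. Since $r|\nabla^2r|\le C$, the number $q(z)^4$ is at most $C$ times the mean of $|\nabla r|^2$ over $D(z,2\delta_1r(z))$. By Fubini's theorem, the mean of $q^4$ over $D_R$ is $O(R^{-2\eta})$. So $q\le R^{-\eta/4}$ on $D_R$, outside a set of relative area $O(R^{-\eta})$. By Lemma \ref{iso}, the mean of $|T|^2$ over $D_R$ is $O((\log R)^{-4})$. Lemma \ref{doub} and the Cauchy--Schwarz inequality now give
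\begin{equation}\label{mono}
\Big|\int(\partial X)(z/R)\,d\mu(z)\Big|\le C_X\,\frac{\mu(D_R)}{(\log R)^2}\qquad(X\in C_c^\infty(\C)).
\end{equation}

Let $\chi\ge0$ be a smooth function with compact support, equal to $1$ on $[0,1]$. Put
$$M(R)=R^{-2}\int\chi(|z|^2/R^2)\,d\mu\asymp R^{-2}\mu(D_R).$$
With $X=z\chi(|z|^2)$, \eqref{mono} reads $|RM'/M|\le C(\log R)^{-2}$. Hence $M(R)$ has a positive finite limit. By Lemma \ref{doub}$(i)$, the functions $g(Rz)$ are bounded in $L^2_{\rm loc}$. By \eqref{mono}, each weak limit is a constant, and $\lim M$ determines this constant. So there is $a\in(0,\infty)$ with
\begin{equation}\label{weak}
g(Rz)\to a^{-2}\quad\text{weakly in }L^2_{\rm loc}.
\end{equation}

\smallskip
(3) \emph{The case $c=1$: conclusion.} Put
$$V_R=RU_R=\frac{r(Rz)}{1+|z|^2},\qquad n_R^2=\int V_R^2\,g_0\,dA .$$
By \eqref{cacc} and \eqref{Xi}, the functions $V_R/n_R$ are bounded in the Sobolev space $H^1$ of the Riemann sphere. Along a sequence $R\to\infty$ they converge weakly in $H^1$, strongly in $L^2$, and almost everywhere. The limit has norm $1$. We may also assume that $n_R$ has a limit in $[0,\infty]$.

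If $n_R\to0$, then $g(Rz)\to\infty$ almost everywhere. If $n_R\to\infty$, then $g(Rz)\to0$ on a set of positive measure. Both contradict \eqref{weak}. So $r(Rz)$ converges almost everywhere, and by \eqref{weak} its limit is $a$. Thus $V_R\to V=a/(1+|z|^2)$, and
\begin{equation}\label{exact}
\lim n_R^2=\int V^2g_0\,dA=\frac{a^2}3=2\int|\partial V|^2dA .
\end{equation}

Fix $b>0$ and $\xi\in C_c^\infty(\C\setminus\{0\})$. For large $R$, the support of $\xi$ is disjoint from $D_{b/R}$. Outside this disc use $|\partial V_R|^2/\Xi_R\ge2\mathrm{Re}(\bar\xi\,\partial V_R)-|\xi|^2\Xi_R$. Then \eqref{cacc} gives
$$\frac1C\int_{D_{b/R}}|\partial V_R|^2dA+\int\big(2\mathrm{Re}(\bar\xi\,\partial V_R)-|\xi|^2\Xi_R\big)dA\le n_R^2 .$$
By \eqref{half} and \eqref{exact}, the limit of this inequality is
$$\frac1C\int_{D_b}|\partial r|^2dA\le\int\Big(2|\partial V|^2-2\mathrm{Re}(\bar\xi\,\partial V)+\frac12|\xi|^2\Big)dA=\frac12\int|2\partial V-\xi|^2dA .$$
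The right side can be made arbitrarily small. Since $b$ is arbitrary, $r$ is constant, and $(i)$ holds.
\end{proof}

\begin{thebibliography}{99}
\small\setlength{\itemsep}{0pt}

\bibitem{AHM} Ameur, Y., Hedenmalm, H., Makarov, N.: Random normal matrices and Ward identities. Ann. Probab. \textbf{43}, 1157--1201 (2015)

\bibitem{AKM} Ameur, Y., Kang, N.-G., Makarov, N.: Rescaling Ward identities in the random normal matrix model. arXiv:1410.4132

\bibitem{An} Anker, J.-P.: The spherical Fourier transform of rapidly decreasing functions. A simple proof of a characterization due to Harish-Chandra, Helgason, Trombi, and Varadarajan. J. Funct. Anal. \textbf{96}, 331--349 (1991)

\bibitem{AL} Arezzo, C., Loi, A.: Moment maps, scalar curvature and quantization of K\"ahler manifolds. Comm. Math. Phys. \textbf{246}, 543--559 (2004)

\bibitem{BEY} Bommier-Hato, H., Engli\v s, M., Youssfi, E.-H.: Bergman kernels, TYZ expansions and Hankel operators on the Kepler manifold. arXiv:1601.03721

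\bibitem{BEY2} Bommier-Hato, H., Engli\v s, M., Youssfi, E.-H.: Radial balanced metrics on the unit ball of the Kepler manifold. arXiv:2004.05228

\bibitem{CL} Cuccu, F., Loi, A.: Balanced metrics on $\C^n$. J. Geom. Phys. \textbf{57}, 1115--1123 (2007)

\bibitem{Do} Donaldson, S.: Scalar curvature and projective embeddings, I. J. Differential Geom. \textbf{59}, 479--522 (2001)

\bibitem{En} Engli\v s, M.: Weighted Bergman kernels and balanced metrics. RIMS K\^oky\^uroku \textbf{1487}, 40--54 (2006)

\bibitem{FS} Fabes, E.B., Stroock, D.W.: The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations. Duke Math. J. \textbf{51}, 997--1016 (1984)

\bibitem{FT} Feng, Z., Tu, Z.: Balanced metrics on some Hartogs type domains over bounded symmetric domains. arXiv:1411.5232

\bibitem{GL} Greco, A., Loi, A.: Radial balanced metrics on the unit disk. J. Geom. Phys. \textbf{60}, 53--59 (2010)

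\bibitem{HKZ} Hedenmalm, H., Korenblum, B., Zhu, K.: Theory of Bergman Spaces. Springer, New York (2000)

\bibitem{HS} Helson, H., Szeg\H o, G.: A problem in prediction theory. Ann. Mat. Pura Appl. \textbf{51}, 107--138 (1960)

\bibitem{LM} Loi, A., Mossa, R.: Berezin quantization of homogeneous bounded domains. Geom. Dedicata \textbf{161}, 119--128 (2012)

\bibitem{LZ} Loi, A., Zedda, M.: Balanced metrics on Cartan and Cartan--Hartogs domains. Math. Z. \textbf{270}, 1077--1087 (2012)

\bibitem{MW} Miles, J., Williamson, J.: A characterization of the exponential function. J. London Math. Soc. \textbf{33}, 110--116 (1986)

\bibitem{Ra} Rawnsley, J.: Coherent states and K\"ahler manifolds. Q. J. Math. Oxford \textbf{28}, 403--415 (1977)

\bibitem{Se} Serre, D.: Divergence-free positive symmetric tensors and fluid dynamics. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35}, 1209--1234 (2018)

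\bibitem{Su} Sun, J.: An infinite dimensional balanced embedding problem II: uniqueness. arXiv:2311.10948

\bibitem{SS} Sun, J., Sun, S.: An infinite dimensional balanced embedding problem I: existence. arXiv:2309.01097

\end{thebibliography}
\end{document}
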